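\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\cx}{\mathop{\rm cx}\nolimits}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tO}{\widetilde O}
\newcommand{\U}{\mathcal U}

\begin{document}

\title{Complexity of subsets of Abelian groups, and the asymptotic size of sets with no unique sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $m(p)$ be the least size of a subset of $\Z/p$ with no unique sum.
We prove that $m(p)=(\frac12+o(1))(\log_3p)^2$, and that the same
formula holds for every finite Abelian group whose order has least
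prime divisor $p$. This answers a question of Kopparty (Problem 27 in
Green's list) in asymptotically exact form, and shows that a
construction of Cao and Yuan has the optimal constant. To get the lower
bound we extract from a set of $n$ elements with no unique sum a
presentation with at most about $\sqrt{2n}$ generators and very short
relations, and we estimate the torsion of the group it defines.
\vspace{2mm}

\noindent MSC (2020): 11B13 (primary), 11B30, 20F05, 05D40 (secondary).
\end{abstract}

\section*{Introduction}

In a finite set of integers, twice the largest element is a sum of two
elements in one way only. Modulo a prime $p$ there are sets in which no
sum is unique, and Kopparty asked for the least size $m(p)$ of such a
set. The question is Problem 27 in Green's list~\cite{Gr}. A lower
bound of order $\log p$ goes back to Straus~\cite{St} and to Browkin,
Divi\v s and Schinzel~\cite{BDS}. Bedert~\cite{Be} showed that
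$m(p)/\log p$ tends to infinity and that $m(p)=O(\log^2p)$. Cao and
Yuan~\cite{CY} raised the lower bound to the order $\log p\log\log p$
and lowered the upper bound to $(\frac12+o(1))(\log_3p)^2$, leaving
open whether this is optimal. The best lower bound so far, due to Hou
and Yang~\cite{HY}, is $2^{-80}(\log p/\log\log p)^2$.

In this paper we determine both the order of $m(p)$ and the leading
constant (Theorem~\ref{main:thm}):
$$m(p)=\left(\tfrac12+o(1)\right)(\log_3p)^2.$$
The new part is the lower bound. It holds, with a power saving in the
error term, in every finite Abelian group whose order has no prime
divisor below $p$ (Theorem~\ref{lower:thm}).

We follow the method by which Pervova and Petronio~\cite{PP} estimated
the complexity of finite Abelian groups. It rests on two facts. The
torsion of a presented Abelian group is bounded by a minor of the
relation matrix, hence by a product with one factor for each relation.
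And a large coefficient can be traded, by repeated doubling, for
logarithmically many generators. Our versions of these facts are
Theorem~\ref{torsion:thm} and Lemma~\ref{doubling:lem}. Determinants
have been applied to unique sums before~\cite{BDS,LS,CY}, and the
difficulty lies in finding the right presentation. We show that a set of
$n\leqslant\log^2p$ elements with no unique sum is contained, up to
errors of negligible complexity, in a sumset $V+V$ with $|V|$ not much
larger than $\sqrt n$ (Theorem~\ref{sumset:thm}). The set then defines
a graph, which turns out to have a vertex cover of size at most about
$\sqrt{2n}$ (Proposition~\ref{graph:prop}). The vertices of this cover
are our generators, and pairs of edges with a common end supply
relations that contribute on average a factor of at most $3$ each
(Proposition~\ref{relations:prop}).

Several other tools are borrowed. The choice of extremal elements in
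Lemma~\ref{leader:lem} is the one used in~\cite{Be,CY}.
Lemma~\ref{det:lem} is an inequality of Schinzel~\cite{Sc}. We use
random sampling in the manner of Katz and Trevisan~\cite{KT}, and spread
families as in the work on sunflowers~\cite{ALWZ}.
Proposition~\ref{spread:prop} extends the bound of Shkredov and
Yekhanin~\cite{SY} on the dimension of the set of popular differences.
Its proof, and the chaining of two relations in
Proposition~\ref{most:prop}, adapt the Kikuchi graph method as applied
to locally decodable codes in~\cite{AGKM}.

\section{Main definitions}
This section fixes the terminology and the notation. Throughout, $G$ is
a finite Abelian group of odd order, and $p$ is the least prime divisor
of $|G|$.

\paragraph{Unique sums}
Pairs written in braces are unordered, and their two entries may
coincide.

\begin{definition}
Let $A\subset G$ and $a,b\in A$. A \emph{partner} of $\{a,b\}$ is a
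pair $\{c,d\}\ne\{a,b\}$ of elements of $A$ with $c+d=a+b$. We say that
$A$ has \emph{no unique sum} if $|A|\geqslant2$ and every pair has a
partner. The least size of such a set is denoted by $m(G)$, and
$m(p)=m(\Z/p)$.
\end{definition}

\begin{definition}
A set $Y\subset G$ is \emph{rectifiable} if there is an injection
$f:Y\to\Z^d$, for some $d$, such that $y_1+y_2=y_3+y_4$ implies
$f(y_1)+f(y_2)=f(y_3)+f(y_4)$.
\end{definition}

\paragraph{Complexity}
We call $B\subset G$ \emph{symmetric} if $0\in B=-B$, and we set
$B^\pm=B\cup(-B)\cup\{0\}$. For a positive integer $R$ we write $RB$
for the $R$-fold sumset $B+\ldots+B$. The next notion is one of the
usual variants of additive dimension.

\begin{definition}
The \emph{complexity} $\cx(B)$ of $B\subset G$ is the least $k$ for
which there are $s_1,\ldots,s_k\in G$ such that each element of $B$ has
the form $\sum\varepsilon_is_i$ with $\varepsilon_i\in\{0,\pm1\}$.
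\end{definition}

\begin{lemma}\label{doubling:lem}
We have $\cx(B^\pm)=\cx(B)\leqslant|B|$. Complexity is subadditive
under unions and sums, and $\cx(RB)\leqslant(1+\log_2R)\cx(B)$.
\end{lemma}

\begin{proof}
For the last assertion replace each $s_i$ by the elements $2^js_i$ with
$0\leqslant j\leqslant\log_2R$. The others are clear.
\end{proof}

\paragraph{Conventions}
From now on $A\subset G$ is a set of $n$ elements with no unique sum.
Implied constants are absolute, and $\tO(x)$ means $O(x\log^{O(1)}n)$.
We fix
$$\gamma=10^{-4},\qquad\eta=\gamma/20,\qquad\rho=n^{-17\gamma}.$$

\section{Torsion estimates}
Here we show that a set with an economical presentation is rectifiable,
and we explain how rectifiable sets restrict the possible partners.

\paragraph{Relation matrices}
The \emph{weight} of an integer vector is the larger of the sum of its
positive entries and the sum of the absolute values of its negative
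entries.

\begin{lemma}\label{det:lem}
The absolute value of the determinant of an integer matrix is at most
the product of the weights of the rows.
\end{lemma}

\begin{proof}
A row of weight $w$ is a sum of $w$ rows of weight $1$, so by
multilinearity we may suppose that all weights are at most $1$. If each
row has two non-zero entries, the columns add up to zero. Otherwise we
expand along a row with at most one non-zero entry and use induction.
\end{proof}

For $T\subset G$, the \emph{value} of $x\in\Z^T$ is
$\sum_{t\in T}x_tt\in G$.

\begin{theorem}\label{torsion:thm}
Let $T,B\subset G$ with $B$ symmetric. Let $x_1,\ldots,x_r\in\Z^T$ be
linearly independent vectors with values in $B$ and weights
$w_1,\ldots,w_r\leqslant6$. Set $M=|T|+\cx(B)$ and $k=M-r$. If
$R(T^\pm\cup B)$ is not rectifiable, then
$$\log p\leqslant\sum_{i=1}^r\log w_i+O\big(k\log(2RM)\big).$$
\end{theorem}

\begin{proof}
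Map $\Z^M$ to $G$ using the elements of $T$ and $\cx(B)$ further
generators realizing the complexity of $B$. Each element of
$Y=R(T^\pm\cup B)$ has a lift of $\ell^1$-norm at most $RM$. Let
$\Lambda$ be generated by the vectors of the kernel with norm at most
$L=13RM$. Each $x_i$ extends to such a vector. Adding at most $k$ more
of them we get a matrix whose rows are a basis of
$\Lambda\otimes\mathbb Q$. The order of the torsion of $\Z^M/\Lambda$
divides every maximal minor of this matrix.

Take a non-zero maximal minor and expand it along its columns not
indexed by $T$, of which there are at most $\cx(B)\leqslant k$. There
are at most $M^k$ terms. By Lemma~\ref{det:lem}, each is the product of
a minor bounded by $L^k$ and a minor bounded by $L^k\prod w_i$. So the
torsion has order at most $(ML^2)^k\prod w_i$.

If this number is less than $p$, the torsion dies in $G$, so the map to
$G$ factors through the free quotient of $\Z^M/\Lambda$. Sending each
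element of $Y$ to the class of a lift of norm at most $RM$ then gives an
injection. It respects the equalities $y_1+y_2=y_3+y_4$ because
$4RM\leqslant L$, so $Y$ is rectifiable.
\end{proof}

\paragraph{Leaders}
The next lemma provides a substitute for the largest element of a set of
integers.

\begin{lemma}\label{leader:lem}
Let $Y$ be rectifiable. In each non-empty $F\subset A$ contained in a
translate of $Y$ one can select an element, called its \emph{leader},
with the following property. If $a,b$ are the leaders of $F,F'$
(possibly $F=F'$), then no partner $\{c,d\}$ of $\{a,b\}$ has $c\in F$
and $d\in F'$.
\end{lemma}

\begin{proof}
Fix $g_F$ with $F\subset g_F+Y$ and select the $x\in F$ for which
$f(x-g_F)$ is lexicographically largest. An equality $a+b=c+d$ with
$c\in F$ and $d\in F'$ then forces $c=a$ and $d=b$.
\end{proof}

Let $B$ be symmetric with $nB$ rectifiable. Join two elements of $A$ if
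their difference is in $B$. Each component of this graph lies in a
translate of $nB$, and we call the leaders of the components the
\emph{$B$-leaders}.

\begin{lemma}\label{B:leader:lem}
The translates of $nB$ by the $B$-leaders cover $A$. The difference of
two distinct $B$-leaders is not in $B$. If $a,b$ are $B$-leaders and
$\{c,d\}$ is a partner of $\{a,b\}$, then none of $a-c$, $a-d$, $b-c$,
$b-d$ is in $B$.
\end{lemma}

\begin{proof}
Only the last claim needs an argument. If $a-c=d-b$ is in $B$, then $c$
is in the component of $a$ and $d$ in that of $b$, against
Lemma~\ref{leader:lem}. The case of $a-d=c-b$ is the same.
\end{proof}

\section{Sets of small complexity}
We now give two ways of producing sets of small complexity from random
identities. The first one already shows that $A$ cannot be covered by
few translates of such a set when $p$ is large.

\paragraph{Sampling}
Let $q_1,\ldots,q_r\in(0,1]$. A random tuple $(z_1,\ldots,z_r)$ is
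\emph{$(q_1,\ldots,q_r)$-spread} if, for each set $J$ of indices, the
subtuple $z_J$ takes no value with probability greater than
$q_J=\prod_{j\in J}q_j$. If all $q_j$ equal $q$ we say
\emph{$q$-spread}.

\begin{lemma}\label{sample:lem}
Consider $K$ random tuples in $Z_1\times\ldots\times Z_r$, with
$r\leqslant8$, each of them $(q_1,\ldots,q_r)$-spread. There is a set
$S$ of size $O(\log(2K)\sum q_j|Z_j|)$ such that each of the tuples has
a possible value with all entries in $S$.
\end{lemma}

\begin{proof}
Put each element of $Z_j$ in $S_j$ with probability $q_j$, all choices
being independent. For one of the tuples $z$ let
$W=\Pr_z(z\in\prod S_j)/\prod q_j$. Then $\mathbb EW=1$ and, with $z'$
an independent copy of $z$,
$$\mathbb EW^2\leqslant\sum_J\Pr(z_J=z'_J)/q_J\leqslant2^r.$$
So $W>0$ with probability at least $2^{-r}$. The union of
$\lceil2^r\log(4K)\rceil$ independent samples works for all the tuples
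with probability at least $3/4$, and its size is at most twice the
expected one with probability at least $1/2$.
\end{proof}

\begin{lemma}\label{orient:lem}
From each of $m$ distinct unordered pairs one can choose an entry so
that no element is chosen more than $\sqrt{2m}$ times.
\end{lemma}

\begin{proof}
Choose an entry belonging to the smaller number of pairs. An element
chosen $k$ times is paired with $k$ elements that belong to at least $k$
pairs each, whence $k^2\leqslant2m$.
\end{proof}

\begin{proposition}\label{cover:prop}
Suppose that $\nu\leqslant n$ translates of a symmetric set $B$ cover
$A$. Then $R(B\cup Y)$ is not rectifiable for some symmetric $Y$ and
some $R$ with $|Y|=O(\sqrt\nu\log n)$ and $\log R=O(\log^2n)$.
\end{proposition}

\begin{proof}
We show that if $4nB$ is rectifiable, then $A$ is covered by at most
$3\nu/4$ translates of $4nB+2S^\pm$, where $|S|=O(\sqrt\nu\log n)$.
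This step can be repeated only $O(\log n)$ times, so the statement
follows with $Y$ the union of $\{0\}$ and the sets $S^\pm$.

Let $|Z|=\nu$ and choose for each $x\in A$ some $\bar x\in Z$ with
$x-\bar x\in B$. Let $\nu'$ be the number of $4B$-leaders. They have
distinct images in $Z$. If $\nu'\leqslant\nu/2$ we are done, so suppose
$\nu'>\nu/2$. Fix a leader $b$ and choose for each leader $a$ a partner
$\{c,d\}$ of $\{a,b\}$. The $\nu'$ pairs $\{\bar c,\bar d\}$ are
distinct, because two leaders giving the same pair differ by an element
of $4B$. Name the entries so that $\bar c$ is the one chosen by
Lemma~\ref{orient:lem}. For uniform $a$, the pair $(a,\bar c)$ is then
$q$-spread with $q=\min\{1,\sqrt{2/\nu'}\}$.

Lemma~\ref{sample:lem} gives $S$ of the required size such that for
every $b$ we have $a,\bar c\in S$ for some $a$. Then
$\bar b-\bar d\in3B+2S^\pm$, and $\bar b\ne\bar d$ since
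$b-d\notin4B$. So the graph on $Z$ defined by differences in
$3B+2S^\pm$ has more than $\nu/2$ non-isolated vertices. Two-colour each
non-trivial tree of a spanning forest and delete its larger colour
class. More than $\nu/4$ points are deleted, and each is adjacent to a
remaining one, as required.
\end{proof}

\begin{remark}
With $B=\{0\}$, this proposition and Theorem~\ref{torsion:thm} give
$m(p)\geqslant(\log p)^{2-o(1)}$, a weak form of the result
of~\cite{HY}.
\end{remark}

\emph{From here to Proposition~\ref{relations:prop} inclusive we assume
that $n$ is larger than a suitable absolute constant and that
$\log p\geqslant\sqrt n$.} We call $B$ \emph{cheap} if it is symmetric
and $\cx(B)\leqslant\sqrt n/\log^6n$.

\begin{corollary}\label{cheap:cor}
If $B$ is cheap then $nB$ is rectifiable, and more than $n/\log^{10}n$
of its translates are needed to cover $A$. In particular, the
$B$-leaders are defined and there are more than $n/\log^{10}n$ of them.
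\end{corollary}

\begin{proof}
If either claim failed, Theorem~\ref{torsion:thm} with $T=\emptyset$
would give $\log p=O(\sqrt n/\log^2n)$. For the second claim we apply it
to the set given by Proposition~\ref{cover:prop}.
\end{proof}

\paragraph{Sums of two spread tuples}
For symmetric $B$, let $X(q,B)$ be the set of $x\in G$ with the following
property. There are two $q$-spread tuples with entries in $A$, each of
length between $0$ and $5$, such that the sum of all their entries, taken
with fixed signs, always lies in $x+B$. The two tuples are defined on
the same probability space and may depend on each other in any way. The
set $X(q,B)$ is symmetric and contains $B$.

\begin{proposition}\label{spread:prop}
For $1/n\leqslant q\leqslant1$ we have $\cx(X(q,B))=\tO(qn+\cx(B))$.
\end{proposition}

\begin{proof}
Let $Z=A\times\{0,\pm1\}$ and $t=\lceil3qn\rceil$, and let $\Omega$ be
the set of $5\times t$ arrays with entries in $Z$. For an array or a
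tuple $\omega$, let $s(\omega)$ be the sum of $\varepsilon a$ over its
entries $(a,\varepsilon)$. Given $x\in X(q,B)$, let $H_x$ be the
bipartite graph on two copies of $\Omega$ whose edges are the
$(\omega,\omega')$ with $s(\omega')-s(\omega)\in x+B$. We claim that
$H_x$ has a matching of size at least $|\Omega|/128$.

Padding with independent uniform entries $(a,0)$, we get $q$-spread
tuples $y,y'\in Z^5$ with $s(y')-s(y)\in x+B$. Take a uniform array and a
uniform position in each row. Writing $y$, respectively $y'$, in these
positions gives a random edge $(\omega,\omega')$ of $H_x$. The density
of $\omega$ with respect to the uniform measure is the average of its
densities for the $t^5$ choices of positions. If two choices agree
exactly in the rows of $J$, the inner product of their densities is the
mean square of the density of $y_J$, which is at most
$(3nq)^{|J|}\leqslant t^{|J|}$. Such an agreement has probability at most
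$t^{-|J|}$. So the density of $\omega$ has mean square at most $32$, and
$\Pr(\omega\in C)^2\leqslant32|C|/|\Omega|$ for all $C\subset\Omega$.
The same holds for $\omega'$. A vertex cover of $H_x$ contains one of
$\omega,\omega'$ with probability at least $1/2$, so it has at least
$|\Omega|/128$ vertices. K\"onig's theorem proves the claim.

Let $j=\lceil\log_2|\Omega|\rceil+1=O(qn\log n)$. Take a maximal sequence
$x_1,\ldots,x_k$ in $X(q,B)$ such that no non-trivial combination with
coefficients in $\{0,\pm1,\pm2\}$ lies in $2jB$. Give colour $i$ to the
matching found in $H_{x_i}$. The union of these matchings is a multigraph
having a subgraph of minimum degree at least $k/256$. If
$k\geqslant768j$, then from a vertex of this subgraph there start at
least $(2j)^j$ walks of length $j$ with no repeated colour. They use at
least $(2j)^j/j!\geqslant2^j>|\Omega|$ different sets of colours. Two
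walks with different sets of colours then have the same end, and this
gives a forbidden combination. Hence $k<768j$.

By maximality, each $x\in X(q,B)$ has $x$ or $2x$ in
$\{\sum n_ix_i:|n_i|\leqslant2\}+2jB$. Since doubling is an automorphism
of $G$, Lemma~\ref{doubling:lem} concludes the proof.
\end{proof}

\section{Approximation by a sumset}
The aim of this section is to place $A$ in a set $V+V+B$, with $V$ small
and $B$ cheap. We first allow some exceptions, and then remove them.

\paragraph{Most elements}
Either a single element has almost all its partners in a small set, or
there are too many spread identities.

\begin{proposition}\label{most:prop}
There are sets $V,E$ and a symmetric set $B_1$ such that
$A\subset((V+V)\cup E)+B_1$ and
$$|V|\leqslant4n^{1/2+15\gamma},\qquad|E|\leqslant n^{1-\gamma},\qquad
\cx(B_1)=\tO(n^{1/2-\gamma}).$$
\end{proposition}

\begin{proof}
Let $q=n^{-1/2-\gamma}$, $X=X(q,\{0\})$ and $B_1=2nX$. In this proof
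``leader'' means $2X$-leader. Assign a partner to each pair of leaders,
injectively: if several pairs of leaders have the same sum, permute them
cyclically, and otherwise choose any partner. Let $Q_0$ be the set of
ordered quadruples $(a,b,c,d)$ such that $\{c,d\}$ is assigned to
$\{a,b\}$. Let $Q$ consist of these quadruples and their reverses
$(c,d,a,b)$. At most $4$ members of $Q$ have given first two entries, or
given last two entries.

Let $\deg(a,c)=\deg(c,a)$ be the number of members of $Q$ with first
entry $a$ and third entry $c$. They have distinct $b$'s and distinct
$d$'s, and $d-b=a-c\notin X$ by Lemma~\ref{B:leader:lem}. Therefore
$\deg(a,c)<1/q$. Call $(a,b,c,d)$ \emph{light} if
$\deg(a,c)\leqslant n^{1/2-15\gamma}$.

Suppose that some leader $a$ starts fewer than $n^{1-\gamma}$ light
members of $Q_0$. Let
$V=\{c-a/2:\deg(a,c)>n^{1/2-15\gamma}\}$, which has the required size.
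All but at most $n^{1-\gamma}$ leaders $b=c+d-a$ lie in $V+V$, and we are
done. So we assume that there is no such $a$ and seek a contradiction.

Let $K=n^{3\gamma}$ and $M=\lceil2n^{5\gamma}\rceil$. Call an element
\emph{rich} if it starts at least $n/K$ members of $Q$. A \emph{move} at
$x$ is a light $(x,b,z,y)\in Q$ with $b$ rich, and $x$ is \emph{good} if
there are at least $n/K$ moves at $x$. All leaders are rich, hence good.
There are at least $n^{1-\gamma}/2$ leaders, so at least
$n^{2-2\gamma}/2$ light members $(a,b,c,d)$ of $Q_0$. At most $n^2/K$ of
them have $d$ not rich. At most $n^2/K$ have $d$ rich and $c$ not good,
because then $(c,d,a,b)$ is a move at $c$. So the set $Q_1$ of those with
$c$ good has at least $n^{2-2\gamma}/4$ members.

A random move at $x$ is \emph{diffuse} if no move has probability above
$2MK/n$. Given a diffuse move $(x,b,z,y)$, choose $(b,w,e,e')$ uniformly
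among the members of $Q$ starting with $b$. Then
\begin{equation}\label{expand:eq}
x=y+w+(z-e-e').
\end{equation}
Write $\|\cdot\|$ for the largest probability of a value. Conditionally
on the move, we have $\|w\|\leqslant4K/n\leqslant q$ and
$\|e\|,\|e'\|\leqslant K/(qn)=n^{-1/2+4\gamma}$. Without conditioning,
lightness and the bound $\|b\|\leqslant8MK/n$ give
\begin{align*}
\|z\|&=O(n^{-1/2-7\gamma}),&\|(z,e)\|,\|(z,e')\|&=O(n^{-1-3\gamma}),\\
\|(e,e')\|&=O(n^{-2+11\gamma}),&\|e\|,\|e'\|&=O(n^{-1+11\gamma}).
\end{align*}
Hence $(z,e,e')$ is $q$-spread. When we use~(\ref{expand:eq}) for two
moves at once, the two further quadruples are chosen independently given
the moves. For good $x$, let $\pi_x$ be the law of $y$ in a uniform move
at $x$. Note that $\pi_x(y)\leqslant n^{-1/2+4\gamma}$.

\emph{Step 1. If $x_1,x_2$ are good and $x_1-x_2\notin X$, then
$\sum_y\min\{\pi_{x_1}(y),\pi_{x_2}(y)\}<1/(2M)$.}
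Otherwise, choose $y$ with probability proportional to the minimum, and
then uniform moves at $x_1$ and $x_2$ ending with $y$. Both are diffuse.
By~(\ref{expand:eq}), $x_1-x_2$ is a signed sum of the entries of the
$q$-spread tuples $(w_1,z_2,e_2,e_2')$ and $(w_2,z_1,e_1,e_1')$, so it
lies in $X$.

\emph{Step 2. Fewer than $M$ members of $Q_1$ have given first and last
entries.}
Suppose that $(a,b_i,c_i,d)$, for $1\leqslant i\leqslant M$, are distinct
members of $Q_1$. For $i\ne j$ we have $c_i-c_j=b_i-b_j\notin X$. Allot
each $y$ to one index $i$ maximizing $\pi_{b_i}(y)$. By Step~1, the
elements allotted to $i$ have $\pi_{b_i}$-measure at least $1/2$. Choose
$i$ uniformly, and then a uniform move at $b_i$ among those whose last
entry $y_1$ is allotted to $i$. Given $i$ this move is diffuse, and
without conditioning
$\|y_1\|\leqslant2n^{-1/2+4\gamma}/M\leqslant q$. With the same $i$,
and otherwise independently, do the same for the $c_i$, getting a move
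with last entry $y_2$. Now $d-a=b_i-c_i$ is a signed sum of the entries
of
$$(y_1,w_1,z_2,e_2,e_2')\qquad\text{and}\qquad(y_2,w_2,z_1,e_1,e_1').$$
The pair $(y_1,w_1)$ is $q$-spread, and so is $(z_2,e_2,e_2')$
conditionally on $i,y_1,w_1$. So the first tuple is $q$-spread, and
likewise the second. Thus $d-a\in X$, against Lemma~\ref{B:leader:lem}.

\emph{Step 3.} Since $|Q_1|>n^2/K+2n$, there are two leaders that start
at least $n/K$ members of $Q_1$ each. For either of them a uniform such
member is a diffuse move, and $\|y\|\leqslant MK/n\leqslant q$ by
Step~2. Then $(y,w)$ is $q$-spread, and~(\ref{expand:eq}) shows that both
leaders lie in $X$. Their difference lies in $2X$, a contradiction.
\end{proof}

\paragraph{All elements}
The exceptional set can be absorbed by sampling.

\begin{theorem}\label{sumset:thm}
We have $A\subset V_0+V_0+B_0$, where $|V_0|\leqslant n^{1/2+16\gamma}$
and $B_0$ is symmetric with $\cx(B_0)\leqslant n^{1/2-4\eta}$.
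\end{theorem}

\begin{proof}
Take $V,E,B_1$ from Proposition~\ref{most:prop}. For $x\in A$ choose
$\bar x\in(V+V)\cup E$ with $x-\bar x\in B_1$. Write each point of $V+V$
in a fixed way as a sum of two elements of $V$, called its letters. Let
$q=n^{-1/2-\gamma/2}$ and $X=X(q,4B_1)$, so that
$\cx(X)=\tO(n^{1/2-\gamma/2})$. The $X$-leaders $a$ have distinct
$\bar a$. By Corollary~\ref{cheap:cor}, the set $A'$ of those with
$\bar a\notin E$ has at least $n/(2\log^{10}n)$ elements.

Fix an $X$-leader $b$. For $a\in A'$ choose a partner $\{c,d\}$ of
$\{a,b\}$, named so that $\bar c\in E$ implies $\bar d\in E$. Then
\begin{equation}\label{absorb:eq}
b\in\bar c+\bar d-\bar a+3B_1.
\end{equation}
The pair $(\bar c,\bar d)$ determines $a$, since $4B_1\subset X$. The
elements $a$ with a given $\bar d$ therefore have distinct $\bar c$ and
distinct $c$, and their differences $a-c=d-b$ agree up to $2B_1$. These
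differences are not in $X$, so there are fewer than $1/q$ such $a$. The
same bound holds for a given $\bar c$.

Divide $A'$ into the four types below, and let $a$ be uniform in the most
numerous type. Let $u,v$ be the letters of $\bar a$, and set
$\sigma=n^{-1/2+3\gamma/4}$. Then $\|a\|=\tO(1/n)$,
$\|u\|,\|v\|=\tO(|V|/n)$ and $\|\bar c\|,\|\bar d\|\leqslant\sigma$.
\begin{enumerate}
\item $\bar c,\bar d\in E$. Then $(\bar c,\bar d)$ is $\sigma$-spread.
\item Only $\bar d$ is in $E$, and at most $n^{0.4}$ elements $a$ with
$\bar c\notin E$ have this $\bar d$. Then
$\|\bar d\|=\tO(n^{-0.6})\leqslant\sigma\rho^2$, so $(\bar d,u,v)$ is
$(\sigma,\rho,\rho)$-spread.
\item Only $\bar d$ is in $E$, and more than $n^{0.4}$ such $a$ have this
$\bar d$. For each value of $\bar d$, use Lemma~\ref{orient:lem} to choose
a letter $y$ of $\bar a$ and a letter $y'$ of $\bar c$. Conditionally on
$\bar d$ we have $\|y\|,\|y'\|\leqslant2n^{-0.2}\leqslant\rho^2$, so
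$(\bar d,y,y')$ is $(\sigma,\rho,\rho)$-spread.
\item $\bar c,\bar d\notin E$. Select greedily at least $n^{0.4}$ elements
$a$ with distinct $\bar c$, distinct $\bar d$ and disjoint $\{u,v\}$.
This is possible because each selection excludes at most $2/q+2|V|$
elements. Take $a$ uniform among the selected ones instead, and use
Lemma~\ref{orient:lem} to choose letters $y$ of $\bar c$ and $y'$ of
$\bar d$. Each entry of $(u,v,y,y')$ has
$\|\cdot\|\leqslant2n^{-0.2}\leqslant\rho^4$, so this tuple is
$\rho$-spread.
\end{enumerate}
In each case $\bar c+\bar d-\bar a$ is a signed sum of the entries of the
tuple and of two more letters. Applying Lemma~\ref{sample:lem} once for
each type, we get a set $S$ of size
$\tO(\sigma|E|+\rho|V|)=\tO(n^{1/2-\gamma/4})$ such that,
by~(\ref{absorb:eq}), every $X$-leader lies in
$V^\pm+V^\pm+3B_1+4S^\pm$. We take $V_0=V^\pm$ and
$B_0=nX+3B_1+4S^\pm$.
\end{proof}

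\section{The graph of a model}
A \emph{model} is a pair $(V,B)$ with $B$ symmetric and
$$A\subset V+V+B,\qquad|V|\leqslant n^{1/2+16\gamma},\qquad
\cx(B)\leqslant n^{1/2-\eta}.$$
The elements of $V$ are its \emph{letters}. For each $a\in A$ we fix a
\emph{label}, that is, a pair of letters $\{u,v\}$ with $a\in u+v+B$. In
this section we show that partners are usually obtained by exchanging
letters between labels, and we study the resulting graph.

\paragraph{Atoms}
A \emph{word} is a formal expression $\pm v_1\pm\ldots\pm v_r$ with
$v_i\in V$ and $1\leqslant r\leqslant8$. It has a value in $G$. A
\emph{subword} is given by a non-empty set of positions.

We define symmetric sets $C_0\subset\ldots\subset C_{257}$, starting from
$C_0=4B$. Given $C_i$, consider the values $x$ of words for which some
random word, with fixed length and signs and with $\rho$-spread letters,
always has its value in $x+2C_i$. There are $n^{O(1)}$ such $x$. By
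Lemma~\ref{sample:lem} there is $S_i\subset V$ of size $\tO(\rho|V|)$
such that all of them lie in
$$C_{i+1}=2C_i+8S_i^\pm.$$
An \emph{atom} is a word such that, for some $i\leqslant256$, its value
is in $C_i$ and no proper subword has its value in $C_{i+1}$.

\begin{lemma}\label{atom:lem}
Every word with value in $4B$ can be partitioned into atoms. Every letter
occurs in $O(\rho^{-7})$ atoms.
\end{lemma}

\begin{proof}
A word has fewer than $256$ subwords, so for some $i\leqslant256$ none of
them has its value in $C_{i+1}\setminus C_i$. Take a partition into as
many subwords as possible with values in $C_i$. Suppose that a proper
subword of a part has its value in $C_{i+1}$, hence in $C_i$. Then its
complement in the part has its value in $2C_i\subset C_{i+1}$, hence in
$C_i$, and the partition can be refined. So all parts are atoms.

For the second claim fix $i$, the length $r$, the signs and the position
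of the given letter. Let $\mathcal F$ be the family of $(r-1)$-tuples
completing it to an atom for this $i$, and suppose
$|\mathcal F|>\rho^{-7}$. Take a maximal set $J$ of positions on which
at least $\rho^{|J|}|\mathcal F|$ members agree. It does not contain all
$r-1$ positions. Choose one of these members uniformly and restrict it to
the other positions. By maximality the resulting word is $\rho$-spread.
Any two of its values differ by an element of $2C_i$, so they all lie in
$C_{i+1}$. This contradicts the definition of an atom.
\end{proof}

\paragraph{Classes}
Divide the letters into \emph{classes} by the equivalence relation
generated by the pairs $u,v$ such that $u-v$ is an atom. We fix a letter
in each class, and use it whenever a class is treated as an element of
$G$. A class, and each of its letters, is \emph{singular} if the class
meets $C_{256}$ or has more than $1/\rho$ letters, and \emph{regular}
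otherwise. Let $Y_0$ consist of the sets $S_i$ and of the classes with
more than $1/\rho$ letters, and set
$$Y=Y_0^\pm,\qquad D=n(B+Y).$$
Then $|Y|=\tO(n^{1/2-\gamma})$ and $\cx(D)=\tO(n^{1/2-\eta})$. Since
$|V|=o(n)$, the set $D$ contains $B$, the values of all atoms, the
differences of letters in the same class, and all singular letters.

Two regular classes are \emph{linked} if they coincide or some atom
contains a letter of each. They are \emph{near} if they are joined by a
chain of at most three links, and \emph{far} otherwise. A set of regular
classes is \emph{small} if it has at most $\rho^{-8}$ members. Each
regular class is linked to $O(\rho^{-8})$ classes, so at most
$$\Delta=\lceil\rho^{-33}\rceil\leqslant n^{0.06}$$
classes are near some member of a given small set.

For classes $U,W$ let $F(U,W)$ be the set of elements of $A$ whose label
has one letter in $U$ and the other in $W$. It lies in a translate of
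$3D$. We use the same notation with a small set $\U$ of classes in place
of $U$, $W$ or both. These sets lie in translates of the cheap set
$3D+2\U^\pm$, so Lemma~\ref{leader:lem} applies to them.

The following observation will be used repeatedly. If $a+b=c+d$ in $A$,
the labels of $a,b$ with positive signs and those of $c,d$ with negative
signs form a word with value in $4B$. Partition it into atoms. Let $w$ be
a regular positive letter whose atom contains no other positive letter.
Since $w\notin C_{256}$, this atom contains at least one negative letter.
We say that $w$ \emph{takes} the negative letters of its atom. \emph{If
$w$ takes only one letter, that letter is in the class of $w$.} Here and
below, letters of a word are counted by position.

\paragraph{The graph}
Let $\Gamma$ be the graph whose edges are the pairs $UW$ of regular
classes that are not linked and have $F(U,W)\ne\emptyset$. Its vertices
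are the ends of its edges. It is simple and has at most $n$ edges. Let
$T$ be a vertex cover of minimum size $\tau$, and let $I$ be the set of
the other vertices, which is independent.

\begin{proposition}\label{graph:prop}
The set $A$ is covered by $n^{0.6}$ translates of $T^\pm+3D$. All degrees
in $\Gamma$ are at least $\tau-\Delta$, and
$$n^{1/2-\eta}<\tau\leqslant\sqrt{2n}+\Delta.$$
In particular, $\Gamma$ has at most $3n^{1/2+\eta}$ vertices.
\end{proposition}

\begin{proof}
An element whose label has a singular letter, or a letter in a class of
$T$, lies in $V+T^\pm+2D$. Any other element lies in one of the at most
$|V|\Delta$ sets $F(U,W)$ with $U,W$ linked. This proves the first claim,
and Corollary~\ref{cheap:cor} then gives $\tau>n^{1/2-\eta}$.

Let $UU'$ and $WW'$ be edges, with neither of $W,W'$ linked to $U$ or
$U'$. Take the leaders of $F(U,U')$ and $F(W,W')$, and a partner
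$\{c,d\}$ of this pair. The four positive letters lie in different atoms,
so each takes exactly one letter. The labels of $c,d$ therefore divide
$U,U',W,W'$ into two pairs, and by Lemma~\ref{leader:lem} these are not
the original pairs. So $U$ is adjacent to $W$ or to $W'$. It follows that
the neighbours of $U$, together with the classes linked to $U$ or $U'$,
form a vertex cover. Hence $U$ has degree at least $\tau-\Delta$. The
remaining claims follow because the degrees add up to at most $2n$.
\end{proof}

The classes that are not vertices can be dispensed with.

\begin{lemma}\label{relabel:lem}
If $V'$ consists of $0$ and the vertices of $\Gamma$, then
$A\subset V'+V'+n^3(B+Y)$.
\end{lemma}

\begin{proof}
It is enough to show that every $20D$-leader $b$ lies in $V'+V'+5D$. Let
$\{u,v\}$ be its label, and let $\U$ be the small set of regular classes
having a letter in a common atom with $u$ or $v$. At most $|V|$ of the
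$20D$-leaders have a singular letter in their label, and each $F(U,W)$
contains at most one of them. Since there are more than $3|V|\Delta$
leaders, one of them, say $a$, has a label $\{w,w'\}$ defining an edge
with both ends far from $\U$.

Take a partner $\{c,d\}$ of $\{a,b\}$. Each of $w,w'$ takes at least one
letter. So the atoms containing $u$ or $v$ contain at most two negative
letters in all, and $b$ differs from their sum by an element of $3D$. It
remains to show that if such a letter $y$ is regular, then its class is a
vertex. Say $\{y,z\}$ is the label of $c$.

If $z$ is not taken by $w$ or $w'$, then $u+v-y-z$ is a union of atoms,
so $b-c\in6D$. If $z$ is taken and singular, it is not taken alone. Then
three letters are taken, $u+v-y$ is a union of atoms, and again
$b-c\in6D$. Both cases contradict Lemma~\ref{B:leader:lem}. So $z$ is
taken and regular, and its class is linked to that of $w$ or $w'$. The
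class of $y$ is in $\U$. Hence the classes of $y$ and $z$ are not linked,
and they form an edge.
\end{proof}

\begin{proposition}\label{reduced:prop}
There is a model in which at most $2n^{1/2-\eta}$ classes are not
vertices.
\end{proposition}

\begin{proof}
Start from $(V_0,B_0)$ of Theorem~\ref{sumset:thm} and apply
Lemma~\ref{relabel:lem} repeatedly, getting $(V_j,B_j)$. The set $B_j$ is
contained in the $n^{3j}$-fold sum of a set of complexity at most
$\cx(B_0)+\tO(jn^{1/2-\gamma})$. For $j\leqslant5n^{2\eta}$,
Lemma~\ref{doubling:lem} gives $\cx(B_j)=\tO(n^{1/2-2\eta})$, so all these
pairs are models. We have $|V_1|\leqslant4n^{1/2+\eta}$, and
$|V_{j+1}|\leqslant|V_j|-n^{1/2-\eta}$ whenever $(V_j,B_j)$ fails the
requirement. So one of them satisfies it.
\end{proof}

\section{Asymptotically exact estimates}
We fix a model as in Proposition~\ref{reduced:prop}. We will find almost
$\tau$ independent relations of small weight among the elements of $T$,
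deduce the lower bound, and then match it by a construction.

\paragraph{Short relations}
Let $\U$ be a non-empty small set of vertices. We say that a letter is in
a set of classes if its class is. An \emph{exit of order $k$} from $\U$
consists of letters $u_1,\ldots,u_k$ in $\U$ and letters
$y_1,\ldots,y_j$, with $0\leqslant j\leqslant k$, such that
$$u_1+\ldots+u_k-y_1-\ldots-y_j\in8D$$
and either $j<k$ or some $y_i$ is not in $\U$. A \emph{test pair} for
$\U$ consists of two vertices $W,W'$, each adjacent to a member of $\U$,
which are far from $\U$ and from each other. Test pairs exist because all
degrees exceed $2\Delta$.

Call $W\in I$ \emph{decomposable} if $w-z-z'\in D$ for some letter $w$ of
$W$ and some letters $z,z'$, each of them singular or in $T$.

\begin{lemma}\label{exit:lem}
Let $W,W'$ be a test pair for $\U$.
\begin{enumerate}
\item There is an exit from $\U$ of order $2$ or $3$. If $W$ and $W'$ are
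not adjacent, there is one of order $2$.
\item If $W,W'\in I$, then one of the following holds:
\begin{enumerate}
\item there is an exit of order $2$ with no $y_i$ in $I$;
\item one of $W,W'$ is decomposable, and $u+u'-y\in8D$ for some letters
$u,u'$ in $\U$ and $y$ in $I$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Take the leaders of $F(\U,W)$ and $F(\U,W')$, with labels $\{u,w\}$ and
$\{u',w'\}$, and a partner of this pair. Each of $w,w'$ takes at least one
letter. At most two negative letters remain untaken, and $u+u'$ differs
from their sum by an element of $8D$.

If this is not an exit, two letters are untaken and both are in $\U$,
while the other two are in $W$ and $W'$. By Lemma~\ref{leader:lem} the
untaken letters must form one label. So $WW'$ is an edge and
$F(\U,\U)\ne\emptyset$. In this case repeat the argument with the leaders
of $F(\U,\U)$ and $F(\U,W)$. The letter in $W$ takes at least one letter.
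The untaken ones give an exit of order $3$, since otherwise the partner
would have one element in $F(\U,\U)$ and the other in $F(\U,W)$. This
proves (1).

For (2), the vertices $W,W'$ are not adjacent, so the first construction
gives an exit. Suppose that one of its untaken letters $y$ is in $I$. If
the atom of $y$ has no positive letter, it consists of the two untaken
letters. Then $u+u'\in8D$ and (a) holds with $j=0$. Otherwise the class of
$y$ is linked to a member of $\U$. Let $\{y,z\}$ be the label containing
$y$. If $z$ were untaken, the other label would make $WW'$ an edge. If $z$
were taken alone, the class of $y$ would be adjacent to $W$ or $W'$. Both
are impossible because $I$ is independent.

So we may assume that $w$ takes $z$ and one more letter $z'$, and that
the other label is $\{z',z''\}$ with $z''$ in $W'$. The classes of $z$ and
$z'$, when regular, are linked to $W$, hence linked neither to the class
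of $y$ nor to $W'$. Each of them is therefore singular or adjacent to a
vertex of $I$, and in the latter case it lies in $T$. Thus $W$ is
decomposable, and (b) holds.
\end{proof}

\begin{proposition}\label{relations:prop}
There are $T_*\subset T$ and a symmetric set $D_*$ with
$\cx(D_*)=\tO(n^{1/2-\eta})$ and $T^\pm+3D\subset T_*^\pm+D_*$, and at
least $|T_*|-n^{1/2-\eta}$ linearly independent vectors in $\Z^{T_*}$
with values in $D_*$, whose weights $w_i\leqslant6$ satisfy
$$\sum\log w_i\leqslant\sqrt{2n}\,\log3+O(n^{1/2-\eta}).$$
\end{proposition}

\begin{proof}
Let $I_0\subset I$ be the set of vertices that are not decomposable. We
\emph{discard} all the classes that are not vertices, and some more
according to the following cases.
\begin{itemize}
\item[(A)] $|I|<3\Delta$. Discard $I$.
\item[(B)] $|I_0|\geqslant3\Delta$. Fix $I_*\subset I_0$ of size
$3\Delta$.
\item[(C)] $|I_0|<3\Delta\leqslant|I|$. Fix $I_*\subset I$ of size
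$3\Delta$, and discard $I_0$.
\end{itemize}
In cases (B) and (C) we also discard the vertices of $T$ that are not
adjacent to all of $I_*$. There are at most $3\Delta^2$ of them, because
a vertex of $I$ is adjacent to all but at most $\Delta$ vertices of $T$.
Let $T_*$ be the undiscarded part of $T$. In these two cases every
non-empty small subset of $T_*$ has a test pair in $I_*$.

For $U\in T_*$ let $\varphi(U)$ be the corresponding basis vector of
$\Z^{T_*}$, and set $\varphi=0$ on the discarded classes. For a letter,
$\varphi$ means $\varphi$ of its class. In case (C) we also set
$\varphi(W)=\varphi(z)+\varphi(z')$ for $W\in I\setminus I_0$, with
$z,z'$ as in the definition of decomposability. Let $P$ be the set of
discarded classes and $D_*=32(D+P^\pm)$. A letter $y$ on which $\varphi$
is defined differs from the value of $\varphi(y)$ by an element of
$4(D+P^\pm)$. So an exit of order at most $3$ involving only such letters
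gives a vector $\sum\varphi(u_i)-\sum\varphi(y_i)$ with value in $D_*$.

Let $L_k$ be the quotient of $\mathbb R^{T_*}$ by the span of the integer
vectors of weight at most $k$ with values in $D_*$, and let
$d_k=\dim L_k$. Let $\Pi_k\subset L_k$ be the convex hull of $0$ and of
the images of the basis vectors. It has at least $d_k$ non-zero extreme
points. For such a point $\xi$, let $\U_\xi$ be the set of $U\in T_*$
such that $\varphi(U)$ has image $\xi$. These sets are non-empty and
disjoint, so at most $\rho^8|V|$ of them are not small. Note that
$2\rho^8|V|\leqslant n^{1/2-\eta}$. We will use the fact that
\begin{equation}\label{extreme:eq}
\text{if $h\xi$ is a sum of $h$ points of $\Pi_k$, then they all equal $\xi$.}
\end{equation}
When an exit has fewer letters $y_i$ than its order, we apply this after
adding zero terms.

\emph{Case} (A). Take $k=3$. If $\U_\xi$ were small, the exit given by
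Lemma~\ref{exit:lem}(1) would contradict~(\ref{extreme:eq}). So
$d_3\leqslant\rho^8|V|$. We take $|T_*|-d_3$ independent vectors of
weight at most $3$, and we use $\tau\leqslant\sqrt{2n}+\Delta$.

\emph{Case} (B). Take $k=2$. For a test pair in $I_*$ only (a) can hold in
Lemma~\ref{exit:lem}(2), so in the same way $d_2\leqslant\rho^8|V|$. The
resulting vectors have weight at most $2$.

\emph{Case} (C). Let $k\geqslant2$ and suppose that $\U_\xi$ is small.
Since (a) would contradict~(\ref{extreme:eq}), (b) holds. Thus the set
$\U'_\xi$ of classes whose image in $L_k$ is $2\xi$ is non-empty. It is
contained in $I$, because $2\xi\notin\Pi_k$. The sets $\U'_\xi$ are
disjoint, so with $x=\min\{\tau,|I|\}$ we get
$$d_2\leqslant x+\rho^8|V|.$$
All classes have their images in the dilate of $\Pi_k$ by $2$, of which
$2\xi$ is an extreme point. An exit of order $h$ from $\U'_\xi$ gives a
vector of weight at most $2h$, so it cannot exist if $2h\leqslant k$. By
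Lemma~\ref{exit:lem}(1), for $k=6$ the sets $\U_\xi$ and $\U'_\xi$ are
never both small, whence $d_6\leqslant2\rho^8|V|$. Choosing first as many
independent vectors of weight at most $2$ as possible, we get for each
$k\geqslant2$ a system of $|T_*|-d_k$ vectors with
\begin{equation}\label{cost:eq}
\sum\log w_i\leqslant\tau\log2+d_2\log(k/2).
\end{equation}

Suppose first that more than $3\Delta\tau$ pairs of distinct vertices of
$T$ are non-adjacent. Given a non-empty small $\U'\subset I$, at most
$3\Delta\tau$ pairs in $T$ fail to be test pairs for $\U'$. So there is
an exit of order $2$ from $\U'$, and $d_4\leqslant2\rho^8|V|$. We
use~(\ref{cost:eq}) with $k=4$. Summing degrees gives
$(\tau-\Delta)(\tau+x)\leqslant2n$. As $x\leqslant\tau$, this implies
$\tau+x\leqslant2\sqrt n+O(\Delta)$, and we conclude because
$2\log2<\sqrt2\log3$.

Otherwise, counting the edges inside $T$ and those between $T$ and $I$
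gives $\tau^2+2\tau x\leqslant2n+O(\Delta\sqrt n)$. We
use~(\ref{cost:eq}) with $k=6$. Since $\log_32<2/3$ and
$x\leqslant\tau$, we have
$$(\tau\log_32+x)^2\leqslant\tfrac49\tau^2+\tfrac73\tau x
\leqslant\tau^2+2\tau x.$$
So $\tau\log2+x\log3\leqslant\sqrt{2n}\log3+O(\Delta)$, as required.
\end{proof}

\paragraph{The lower bound}
We now drop the standing assumptions on $n$ and $p$. Let $\delta=10^{-6}$.

\begin{theorem}\label{lower:thm}
If $G$ contains a set of $n$ elements with no unique sum, then
$$\log_3p\leqslant\sqrt{2n}+O(n^{1/2-\delta}).$$
\end{theorem}

\begin{proof}
By Lemma~\ref{leader:lem} the set $A^\pm$ is not rectifiable, so
Theorem~\ref{torsion:thm} gives $\log p=O(n\log n)$. We may therefore
suppose that $n$ is large, and of course that $\log p\geqslant\sqrt n$.
By Propositions~\ref{graph:prop} and~\ref{relations:prop}, $A$ is covered
by $n^{0.6}$ translates of $T_*^\pm+D_*$. Proposition~\ref{cover:prop}
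gives a symmetric $Y'$ of size $\tO(n^{0.3})$ such that
$R(T_*^\pm\cup D_*\cup Y')$ is not rectifiable, with
$\log R=O(\log^2n)$. Apply Theorem~\ref{torsion:thm} to $T_*$, to
$D_*\cup Y'$ and to the vectors of Proposition~\ref{relations:prop}. Here
$k=\tO(n^{1/2-\eta})$, so
$\log p\leqslant\sqrt{2n}\log3+\tO(n^{1/2-\eta})$, and $\eta>\delta$.
\end{proof}

\paragraph{The upper bound}
The next estimate is due to Cao and Yuan~\cite{CY}. We include a proof
for completeness, grouping equal digits as in Yao's method for evaluating
powers~\cite{Ya}.

\begin{proposition}\label{upper:prop}
For large $p$ we have
$m(p)\leqslant\frac12(\log_3p)^2+O(\log^2p/\log\log p)$.
\end{proposition}

\begin{proof}
Let $L=\lceil\log_3p\rceil$. We first construct $H\subset\Z/p$ of size
$L+O(L/\log L)$ such that for each $b\in H$ we have $3b=y_1+y_2+y_3$,
with the $y_i\in H$ not all equal to $b$.

Let $h=\lceil\log_2L\rceil$. To \emph{merge} a non-empty list of
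$\ell\leqslant L$ residues, repeat the following $h$ times: append $0$ if
the length is odd, divide the list into pairs, and replace each pair
$y_1,y_2$ by $(y_1+y_2)/3$. This produces at most $\ell+h$ residues, the
last one being $3^{-h}$ times the sum of the list. Let
$k=\lfloor\frac12\log_9L\rfloor$, and write an integer
$1\leqslant N\leqslant p$ as $\sum d_j3^{kj}$ with $0\leqslant d_j<3^k$.
For each non-zero digit $d$ that occurs, merge the powers $3^{kj}$ with
$d_j=d$. Then merge the list in which the result for $d$ is repeated $d$
times, whose length is at most $9^k\leqslant\sqrt L$. We reach
$3^{-2h}N$ after producing $O(L/\log L)$ residues.

Let $H$ consist of $0,1,3,\ldots,3^L$ and of the residues produced for
$N=p$ and for $N\equiv3^{L+2h}$. A non-zero produced residue $b$, in
particular $b=3^L$, satisfies $3b=y_1+y_2+0$. For $i<L$ we have
$3\cdot3^i=3^{i+1}+0+0$. The computation for $N=p$ starts from non-zero
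residues and ends with $0$, so at some step $y_1+y_2+0=0$ with
$y_1\ne0$. Thus $H$ is as required.

We claim that $H+H$, which has at most $|H|(|H|+1)/2$ elements, has no
unique sum. Regrouping the terms gives a partner of
$\{b_1+b_2,b_3+b_4\}$ unless three of the $b_i$ coincide. In that case
the pair is $\{2b,b+b'\}$, and $\{3b-y_i,y_i+b'\}$ is a partner unless
$y_i-b\in\{0,b-b'\}$. This cannot hold for all three $i$, because the
$y_i-b$ add up to zero, are not all zero, and $p>3$.
\end{proof}

\begin{theorem}\label{main:thm}
For every finite Abelian group $G$ whose order has a sufficiently large
least prime divisor $p$, we have
$$\tfrac12(\log_3p)^2-O\big((\log p)^{2-2\delta}\big)\;\leqslant\;m(G)\;
\leqslant\;\tfrac12(\log_3p)^2+O\left(\frac{\log^2p}{\log\log p}\right).$$
In particular, $m(p)=(\frac12+o(1))(\log_3p)^2$.
\end{theorem}

\begin{proof}
Since $G$ contains $\Z/p$, the upper bound follows from
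Proposition~\ref{upper:prop}. It shows that $m(G)=O(\log^2p)$, so
Theorem~\ref{lower:thm} gives
$\sqrt{2m(G)}\geqslant\log_3p-O((\log p)^{1-2\delta})$. Squaring yields
the lower bound.
\end{proof}

\begin{remark}
No attempt was made to optimize $\delta$. The two error terms in
Theorem~\ref{main:thm} are of different orders, and we do not determine
the second term in the expansion of $m(p)$.
\end{remark}

\end{document}
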